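\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{openproblem}{Open Problem}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title[Endpoint trace inequalities and canceling operators]{Endpoint trace inequalities for vector fields and differential operators canceling on subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The inequality
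\[
 \int_{\R^n}|D^{k-1}u|\,d\mu\le C\,\sup_{x,r}\frac{\mu(B(x,r))}{r^{n-1}}\;\|A(D)u\|_{L^1}
\]
is proved to hold for all measures $\mu$ exactly when the homogeneous operator $A(D)$ of order $k$ is elliptic and canceling on every two-dimensional subspace. This extends the Meyers--Ziemer inequality to the largest possible class of operators and settles the endpoint case left open by Gmeineder, Rai\c{t}\u{a} and Van Schaftingen. A corresponding estimate holds for odd kernels and measures of any integer dimension between $1$ and $n-1$. We deduce that a function of bounded deformation has a Lebesgue point at $\Ha^{n-1}$-almost every point outside its jump set. The proof also gives the conjectured optimal dimension bound for measures annihilated by a homogeneous differential operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Limiting Sobolev inequalities}
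Let $n\ge2$ and let $A(D)$ be a homogeneous linear differential operator of order $k\ge1$ on $\R^n$, with constant coefficients, between Euclidean spaces $V$ and $E$. It is \emph{elliptic} when $A(\xi)$ is injective for all $\xi\ne0$. By the work of D.\,Ornstein \cite{Or}, $\|A(D)u\|_{L^1}$ controls in $L^1$ only the obvious derivatives of order $k$. What happens at order $k-1$ depends on the following condition.

\begin{definition}
The operator $A(D)$ is \emph{canceling on} a linear subspace $\Pi\subseteq\R^n$ if
\[
 \bigcap_{\xi\in\Pi\setminus\{0\}}A(\xi)[V]=\{0\}.
\]
\end{definition}

\begin{theorem}[J.\,Van Schaftingen \cite{VS}]\label{thmVS}
One has $\|D^{k-1}u\|_{L^{n/(n-1)}}\le C\|A(D)u\|_{L^1}$ for all $u\in C_c^\infty(\R^n;V)$ exactly when $A(D)$ is elliptic and canceling on $\R^n$.
\end{theorem}

\subsection{Known refinements and trace inequalities}
For a positive measure $\mu$, set $\|\mu\|_s=\sup_{x,r}r^{-s}\mu(B(x,r))$. For the gradient, N.\,G.\,Meyers and W.\,P.\,Ziemer \cite{MZ} proved that
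\begin{equation}\label{MZ}
 \int_{\R^n}|u|\,d\mu\le C\|\mu\|_{n-1}\|Du\|_{L^1}.
\end{equation}
Measures with a density in $L^n$ give back the Sobolev inequality. Densities in $L^{n,\infty}$ give its Lorentz refinement and Hardy's inequality, and singular measures give traces on hypersurfaces and on fractal sets. The proof of \eqref{MZ} uses the coarea formula, which has no counterpart for general operators.

Several consequences of \eqref{MZ} have been extended to the operators of theorem~\ref{thmVS}. The Hardy inequality is due to P.\,Bousquet and J.\,Van Schaftingen \cite{BVS}, and the estimate in $L^{n/(n-1),1}$ to D.\,Stolyarov \cite{Sto}. See also \cite{HS,RSS} for divergence-free fields. F.\,Gmeineder, B.\,Rai\c{t}\u{a} and J.\,Van Schaftingen \cite{GRVS} estimated $D^{k-1}u$ in $L^{s/(n-1)}(\mu)$ when $\|\mu\|_s<\infty$ and $n-1<s\le n$.

At the endpoint $s=n-1$, they showed that ellipticity and cancellation on all two-dimensional subspaces (\emph{strong cancellation}) are necessary. They also obtained traces on hyperplanes for $\mathbf C$-elliptic operators, whose symbol is injective for all complex $\xi\neq0$. The endpoint inequality for general measures was left open. To our knowledge it has remained so even for the symmetric derivative on $\R^2$.

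\subsection{The endpoint trace inequality}
The necessary condition turns out to be sufficient.

\begin{theorem}\label{thmMain}
There is $C$ such that
\[
 \int_{\R^n}|D^{k-1}u|\,d\mu\le C\|\mu\|_{n-1}\|A(D)u\|_{L^1}
\]
for all $u\in C_c^\infty(\R^n;V)$ and all positive measures $\mu$ if and only if $A(D)$ is elliptic and canceling on every two-dimensional subspace.
\end{theorem}

When $n=2$, the hypothesis is that of theorem~\ref{thmVS}. In every dimension it holds for all $\mathbf C$-elliptic operators \cite{GRVS}. The sufficiency is the case $d=n-1$ of the next result, whose case $d=1$ applies to every operator of theorem~\ref{thmVS}.

\begin{theorem}\label{thmKernel}
Let $d\in\{1,\dots,n-1\}$ and let $K\in C^\infty(\R^n\setminus\{0\})$ be odd and homogeneous of degree $-d$. If $A(D)$ is elliptic and canceling on every subspace of dimension $n-d+1$, then for all $u\in C_c^\infty(\R^n;V)$ and all positive measures $\mu$,
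\[
 \int_{\R^n}|K*A(D)u|\,d\mu\le C\|\mu\|_{d}\|A(D)u\|_{L^1}.
\]
\end{theorem}

Theorem~\ref{thmKernel} is proved in section~\ref{secProof} and theorem~\ref{thmMain} in section~\ref{secNec}, where we also treat $D^{k-m}u$ for odd $m$. Section~\ref{secBD} answers a question on functions of bounded deformation left open by L.\,Ambrosio, A.\,Coscia and G.\,Dal Maso \cite{ACDM}.

\subsection{Measures and cocanceling operators}
Following \cite{ADHR}, a homogeneous operator $L(D)$ acting on $E$-valued maps is \emph{$d$-cocanceling} if $\bigcap_{\xi\in\Pi}\ker L(\xi)=\{0\}$ for every subspace $\Pi$ of dimension $n-d+1$.

\begin{theorem}\label{thmDim}
Let $d\in\{1,\dots,n-1\}$ and let $L(D)$ be $d$-cocanceling. If an $E$-valued Radon measure $f$ satisfies $L(D)f=0$ in an open set, then $|f|\ll\Ha^d$ in that set.
\end{theorem}

This proves, for homogeneous operators, the conjecture of A.\,Arroyo-Rabasa, G.\,De Philippis, J.\,Hirsch and F.\,Rindler \cite{ADHR}, also raised by B.\,Rai\c{t}\u{a}. It was known for first-order and scalar second-order operators \cite{ADHR}, and for $f=A(D)u$ with $A(D)$ $\mathbf C$-elliptic \cite{AR}. The hypothesis is necessary: if $L(\xi)e=0$ on $\Pi$, then $L(D)$ annihilates $e\,\Ha^{d-1}|_{\Pi^\perp}$. The proof is in section~\ref{secStop}.

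\subsection{Method and notation}
Section~\ref{secFUP} derives an uncertainty principle from the multilinear Kakeya inequality. It implies that solutions of $L(D)f=0$ with constant direction are nearly invariant along $d$-dimensional planes at small scales (section~\ref{secPos}). It also implies that the density of such a measure cannot build up along a Lipschitz graph (section~\ref{secGraph}). A stopping time argument then controls $K*f$ as long as the direction of $f$ varies little (section~\ref{secStop}). The other scales are summable when $f$ is an extremizer of the inequality (section~\ref{secProof}).

Several ideas come from earlier work. Reduction to a constant direction is central in \cite{DPR,Sto}. Section~\ref{secFUP} is inspired by \cite{ACP,BD,BG}. The stopping times are in the spirit of \cite{DS}, the link between projections, cones and Lipschitz graphs comes from \cite{MO,CT}, and a related surgery on curves appears in \cite{HS}.

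Throughout, $m=n-d$, and $L(D)$ is $d$-cocanceling of order $\ell\ge1$. A \emph{plane} is a $d$-dimensional linear subspace $W$, and $\nabla_W$ is the gradient along it. \emph{Dyadic} numbers are integer powers of $2$. A set is \emph{$t$-separated} if its points are at mutual distances at least $t$. The \emph{spectrum} of $w$ is the support of $\widehat w(\xi)=\int e^{-2\pi ix\cdot\xi}w\,dx$.

On any Euclidean space, $g_t$ is the $L^1$-normalized dilate of $g$, and we fix three radial functions:
\begin{itemize}
\item $\varrho$, a smooth probability density, positive exactly on the open unit ball;
\item $\zeta$, smooth, radially nonincreasing, equal to $1$ on $B(0,\frac12)$ and to $0$ outside $B(0,1)$;
\item $\phi$, defined by $\widehat\phi=\zeta$.
\end{itemize}
The positive constants $c,C$ may always depend on $n$, $L$ and $K$.

\section{An uncertainty principle for sparse sets}\label{secFUP}

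Let $\mathcal Q$ be the space of real polynomials of degree at most $2\ell$, with a Euclidean norm. For a unit vector $e\in E$, let $p=p_e$ be the polynomial $|L(\xi)e|^2$ divided by its norm. For every plane $W$ and unit vector $v\in W$,
\begin{equation}\label{nondeg}
 \sup\{p(v+\omega):\omega\in W^\perp,\ |\omega|\le1\}\ge c .
\end{equation}
Indeed, if the supremum were zero, $p$ would vanish on $\R v+W^\perp$ by homogeneity. The bound is uniform by compactness. All constants below are independent of $e$.

\subsection{Tangent planes of finite sets}
We use the multilinear Kakeya inequality of L.\,Guth \cite{Gu} in the form of \cite[theorem 1]{CV}. If $T_1,\dots,T_N$ are the $2$-neighbourhoods of lines with unit directions $v_1,\dots,v_N$, then
\begin{equation}\label{kakeya}
 \int_{\R^n}\Bigl(\sum_{i_0,\dots,i_d}|v_{i_0}\wedge\dots\wedge v_{i_d}|\,1_{T_{i_0}}\cdots1_{T_{i_d}}\Bigr)^{1/d}\le CN^{(d+1)/d}.
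\end{equation}

\begin{lemma}\label{lemTangent}
Let $Y\subset\Z^n$ be finite and $0<\eta<1$. There are planes $(W_y)_{y\in Y}$ such that, for each line with unit direction $v$, at most $C\eta^{-1}(\#Y)^{1/(d+1)}$ points $y\in Y$ lie within distance $1$ of the line and satisfy $\dist(v,W_y)>\eta$.
\end{lemma}

\begin{proof}
Attach to each point a list of vectors, initially empty. Call a point active for a line with direction $v$ if it is within distance $1$ of the line, its list has at most $d$ vectors, and $v$ is at distance more than $\eta$ from their span. As long as some line has more than $N=C_0\eta^{-1}(\#Y)^{1/(d+1)}$ active points, append its direction to their lists. At most $(d+1)\#Y/N$ lines are used.

A list of $d+1$ vectors has a wedge product of norm at least $\eta^d$. By \eqref{kakeya}, the number of points with such a list is at most $C\eta^{-1}(\#Y/N)^{(d+1)/d}$, which is at most $\#Y/2$ if $C_0$ is large. At every other point choose a plane $W_y$ containing the list. These points contribute at most $N$ to the count for any line. Repeat the construction on the remaining points and sum the geometric series.
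\end{proof}

\subsection{Localization in space and frequency}
A set $X\subset\R^n$ is \emph{$r$-sparse} if its intersection with each ball of radius $r^2$ can be covered by $r^{d+2/3}$ balls of radius $r$. Fix $\vartheta=1/(9n)$ and a Schwartz function $\varphi$ with spectrum in $B(0,1)$ and $|\varphi|\ge1$ on $B(0,2n)$.

\begin{lemma}\label{lemStep}
Let $r\ge2$, let $X$ be $r$-sparse, and put $Y=\{y\in\Z^n:\dist(ry,X)\le nr\}$ and $\varphi^y=\varphi(\cdot/r-y)$. There are planes $(W_y)_{y\in Y}$ with the following property. If $q\in\mathcal Q$, $\|q\|\le1$, and $w\in L^2$ has spectrum in $\{|\xi|\le2,\ |q|\le r^{-2}\}$, then
\[
 \sum_{y\in Y}\int_{\dist(\nabla q(\xi),W_y)>r^{-\vartheta}}|\widehat{\varphi^yw}(\xi)|^2\,d\xi\le Cr^{-\vartheta}\|w\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Cut $\Z^n$ into cubes of side $\lceil r\rceil$. Each contains at most $Cr^{d+2/3}$ points of $Y$. Apply lemma~\ref{lemTangent} in each cube with $\eta=cr^{-\vartheta}$.

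Put $H_\xi(z)=\widehat{\varphi^zw}(\xi)$ for $z\in\R^n$, so that $\iint|H_\xi(z)|^2\,dz\,d\xi=C\|w\|_{L^2}^2$. Only frequencies with $|\xi|\le3$ and $|\nabla q(\xi)|>r^{-\vartheta}$ matter. Fix one and let $v=\nabla q(\xi)/|\nabla q(\xi)|$.

We have $\widehat{H_\xi}(\omega)=\widehat\varphi(-\omega)\widehat w(\xi+\omega/r)$. On the support of this function, $|\omega|\le1$ and $|q(\xi)+\nabla q(\xi)\cdot\omega/r|\le Cr^{-2}$. Thus $\omega\cdot v$ lies in an interval of length $C/\rho$, where $\rho=r^{1-\vartheta}$. Reproducing $H_\xi$ by a convolution gives
\[
 |H_\xi(y)|^2\le\frac C\rho\int_{\R^n}\frac{|H_\xi(y-z)|^2\,dz}{(1+|z\cdot v|/\rho+|z-(z\cdot v)v|)^{n+1}}.
\]
A tube of radius $1$ and length $\rho$ parallel to $v$ meets boundedly many cubes. It therefore contains at most $Cr^{\vartheta+1-1/(3n)}=C\rho r^{-\vartheta}$ points $y$ with $\dist(\nabla q(\xi),W_y)>r^{-\vartheta}$. The sum of $|H_\xi(y)|^2$ over all such points is then at most $Cr^{-\vartheta}\|H_\xi\|_{L^2}^2$. Integrate in $\xi$.
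\end{proof}

Let $J=\dim\mathcal Q$. Given $R$, put $r_i=R^{(\vartheta/5)^i}$ for $0\le i\le J$.

\begin{proposition}\label{propFUP}
There is $c_0\in(0,(\vartheta/5)^J]$ such that the following holds for large $R$. If $X$ is $r_i$-sparse for $0\le i\le J$, there are countably many functions $\Phi_j$ and planes $W_j$ such that
\begin{enumerate}[(i)]
\item $\Phi_j$ has spectrum in $B(0,R^{-c_0})$, and $\sum_j(|\Phi_j|^2+R^{2c_0}|\nabla\Phi_j|^2)\le C$;
\item for each $x\in X$, some $j$ satisfies $|\Phi_j|\ge1$ on $B(x,R^{c_0})$;
\item if $w\in L^2$ has spectrum in $\{|\xi|\le1,\ p\le R^{-2}\}$, then
\[
 \sum_j\|\nabla_{W_j}(\Phi_jw)\|_{L^2}^2\le CR^{-2c_0}\|w\|_{L^2}^2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We build a tree. A node of depth $i$ carries a set $S\subset B(0,2)$ and a subspace $I\subseteq\mathcal Q$ of dimension $i+1$, containing $p$, such that $|q|\le r_i^{-2}\|q\|$ on $S$ for all $q\in I$. It also carries a function $\tilde w$ with spectrum in $S$. Only $\tilde w$ depends on $w$. The root carries the set in (iii), $\R p$ and $w$.

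At a node of depth $i$, apply lemma~\ref{lemStep} with $r=r_i$ to an orthonormal basis of $I$. For $y\in Y$, the function $\varphi^y\tilde w$ has spectrum in $S^+=S+B(0,1/r)$, and on $S^+$ we have $|q|\le Cr^{-1}\|q\|$ for $q\in I$. There are two cases.

Suppose that $\dist(\partial_\omega q,I)>r^{-\vartheta/2}$ for some unit $q\in I$ and unit $\omega\perp W_y$. Let $I'=I+\R\,\partial_\omega q$. Let $S'$ be the part of $S^+$ where the gradients of the basis are within $r^{-\vartheta}$ of $W_y$. On $S'$, every $q'\in I'$ satisfies $|q'|\le Cr^{-\vartheta/2}\|q'\|\le r_{i+1}^{-2}\|q'\|$. We create a child carrying $S'$, $I'$ and the Fourier projection of $\varphi^y\tilde w$ on $S'$. By lemma~\ref{lemStep}, the squared norms of the discarded parts sum to at most $Cr^{-\vartheta}\|\tilde w\|^2_{L^2}$.

Otherwise we create a leaf carrying $W_y$ and $\varphi^y\tilde w$. By induction on the order, all derivatives of $p$ along $W_y^\perp$ are within $Cr^{-\vartheta/2}$ of $I$. Hence they are bounded by $Cr^{-\vartheta/2}$ on $S^+$. Taylor's formula gives $p(\xi+\omega)\le Cr^{-\vartheta/2}$ for $\xi\in S^+$, $\omega\perp W_y$ and $|\omega|\le4$. By \eqref{nondeg} and homogeneity, the projection of such a $\xi$ on $W_y$ has length at most $Cr^{-\vartheta/(4\ell)}$.

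Since $\dim I\le J$, every branch ends within $J$ steps. For a leaf $j$, let $W_j$ be its plane, $w_j$ its function, and $\Phi_j$ the product of the factors $\varphi^y$ along its branch. Properties (i) and (ii) hold for small $c_0$. As $\sum_y|\varphi^y|^2\le C$, we have
\[
 \sum_j\|w_j\|_{L^2}^2\le C\|w\|_{L^2}^2,\qquad\sum_j\|\Phi_jw-w_j\|_{L^2}^2\le Cr_J^{-\vartheta}\|w\|_{L^2}^2 .
\]
All these functions have spectrum in $B(0,2)$, and $\|\nabla_{W_j}w_j\|_{L^2}\le Cr_J^{-\vartheta/(4\ell)}\|w_j\|_{L^2}$. This gives (iii).
\end{proof}

\section{Measures with constant direction}\label{secPos}

Let $f$ be a finite $E$-valued measure and $\nu=|f|$. For a ball $B=B(x,r)$, define its density, energy and excess by
\begin{gather*}
 \theta(x,r)=r^{-d}\nu(6B),\qquad \En(x,r)=r^d\theta(x,r)^2=\theta(x,r)\,\nu(6B),\\
 \alpha(x,r)=\min_W\ \sup\Bigl\{r^{1-d}\Bigl|\int\nabla_W\psi\,d\nu\Bigr|:\psi\in C^2_c(3B),\ |D^2\psi|\le r^{-2}\Bigr\}.
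\end{gather*}
We also write $\theta(B)$ and $\En(B)$. Note that $\alpha\le C\theta$.

\begin{definition}
The ball $B$ is \emph{$\eps$-polarized} if $L(D)f=0$ in $3B$ and $|f-e\nu|(3B)\le\eps\nu(6B)$ for some unit vector $e$. It is \emph{$\eps$-invariant} (along a minimizing plane $W$) if $\alpha(x,r)\le\eps\theta(x,r)$.
\end{definition}

Our statements about a single ball are trivial when $\nu(6B)=0$. Otherwise they reduce to the \emph{normalized} case, where $B=B(0,1)$, $\nu(6B)=1$ and $f$ vanishes outside $6B$.

\begin{proposition}\label{propPos}
Let $B=B(x,r)$ be $0$-polarized, let $t\le r/2$ and let $Z\subset2B$ be $t$-separated. Then
\begin{align}
 \sum_{z\in Z}\En(z,t)&\le C_b(r/t)^b\,\En(B)\quad\text{for every }b>0,\label{E0}\\
 \sum_{z\in Z}t^d\alpha(z,t)^2&\le C(t/r)^c\,\En(B).\label{E1}
\end{align}
\end{proposition}

\begin{proof}
Normalize $B$. We may assume that $t$ is small. We have $p(D)\nu=0$ in $3B$. The estimate \eqref{E0} is trivial for $b=d$. Suppose that it holds, for all $0$-polarized balls, with some $b\in(0,d]$. We claim that
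\begin{equation}\label{E1b}
 \sum_{z\in Z}t^d\alpha(z,t)^2\le C_bt^{c_1-b},
\end{equation}
where $c_1>0$ does not depend on $b$. Put $R=t^{-1/4}$ and $s=t^{1+\eta}$, with $\eta=c_0/(4n+8)$. Call $z\in Z$ \emph{light} if $\theta(z,sr_i)\le r_i^{-1/2}\theta(z,sr_i^2)$ for some $i$, and \emph{heavy} otherwise.

\emph{Light points.} Fix $i$ and let $\rho=sr_i$. Let $Z'$ be a maximal $\rho$-separated set of points that are light for this $i$, and let $Z''\subseteq Z'$ be maximal $2\rho r_i$-separated. By \eqref{E0} in the balls $B(z,\rho)$, $z\in Z'$, the sum of $\En(z,t)$ over these light points is at most
\[
 C\Bigl(\frac\rho t\Bigr)^b\sum_{Z'}\En(z,\rho)\le C\Bigl(\frac\rho t\Bigr)^br_i^{-1/2}\sum_{Z''}\En(z,2\rho r_i)\le Cr_i^{-1/2}t^{-b}.
\]
This is acceptable for \eqref{E1b}, since $\alpha\le C\theta$.

\emph{Heavy points.} Take a $\rho$-separated set of heavy points in a ball of radius $\rho r_i$, and let $z_0$ minimize $\nu(B(z,6\rho))$ on it. The balls $B(z,6\rho)$ have bounded overlap and lie in $B(z_0,6\rho r_i)$. Since $z_0$ is heavy, the set has at most $Cr_i^{d+1/2}$ elements. So the heavy points, dilated by $1/s$, form an $r_i$-sparse set for each $i$.

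Let $\nu'$ be the restriction of $\nu$ to $B(0,2.8)$ and let $\omega(y)=(1+|y|)^{-n-1}$. Applying \eqref{E0} in balls of a fixed small radius, we get
\begin{equation}\label{L2}
 \|\omega_\sigma*\nu'\|_{L^2}^2\le C\sigma^{-m-b}\qquad(0<\sigma\le1).
\end{equation}
Take a cutoff $\chi\in C_c^\infty(B(0,2.8))$ equal to $1$ on $B(0,2.5)$, and set $w=\phi_s*(\chi\nu)$. The distribution $p(D)(\chi\nu)$ is a sum of derivatives of order less than $2\ell$ of measures bounded by $C\nu'$. Hence $|w|+s^{-1}|p(sD)w|\le C\omega_s*\nu'$. The part of $w$ with frequencies in $\{p(s\xi)>R^{-2}\}$ thus has squared norm at most $CR^4s^2s^{-m-b}$. Apply proposition~\ref{propFUP}, at scale $s$, to the other part. Since $3t\le sR^{c_0}$,
\[
 \sum_{z\text{ heavy}}\min_W\|s\nabla_Ww\|^2_{L^2(B(z,3t))}\le C(R^{-2c_0}+R^4s^2)s^{-m-b}.
\]
A test function $\psi$ in the definition of $\alpha(z,t)$ satisfies $t|\nabla\psi-\phi_s*\nabla\psi|\le C\frac st\,\omega(\frac{\cdot-z}t)$. Therefore
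\[
 t^d\alpha(z,t)^2\le Ct^{m+2}\min_W\|\nabla_Ww\|^2_{L^2(B(z,3t))}+C(s/t)^2t^m\|\omega_t*\nu'\|^2_{L^2(B(z,t))}.
\]
The sum over heavy points is at most $C(t^{c_0/4}+t^{2\eta})t^{-b}$. This proves \eqref{E1b}.

\emph{Improving $b$.} Let $t'=t^{1+\eta'}$ with $\eta'=c_1/(2d+4)$, and let $y\in B(z,t)$. Take a bump at scale $t'$ equal to $1$ on $B(y,6t')$. Compare it with the average of its translates by vectors of length at most $t$ in the plane that realizes $\alpha(z,t)$. This gives
\[
 \theta(y,t')\le C\theta(z,t)+C(t/t')^{d+2}\alpha(z,t).
\]
If $Y\subset2B$ is $t'$-separated and $Z\subseteq Y$ is maximal $t$-separated, then \eqref{E1b} and the Cauchy--Schwarz inequality yield
\[
 \sum_Y\En(y,t')\le C\sum_Zt^d\theta(z,t)\bigl(\theta(z,t)+t^{-c_1/2}\alpha(z,t)\bigr)\le Ct^{-b}.
\]
So \eqref{E0} holds with $b/(1+\eta')$ in place of $b$. By iteration it holds for all $b>0$. Finally, \eqref{E1} is \eqref{E1b} with $b$ small.
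\end{proof}

\begin{lemma}\label{lemCompact}
Fix $b$ and $t/r$, and assume that $Z\subset B$. Then \eqref{E0} and \eqref{E1} hold for $\eps$-polarized balls if $\eps$ is small enough, with constants that do not depend on $t/r$.
\end{lemma}

\begin{proof}
The case $t>r/4$ is trivial. Take a sequence of normalized measures with $\eps\to0$, and of sets $Z$. Along a subsequence the vectors $e$ and the sets $Z$ converge, and $\nu\to\nu_\infty$ weakly. The ball $B$ is $0$-polarized for $e\nu_\infty$. The upper limits of $\theta(z,t)$ and $\alpha(z,t)$ are bounded by $C\theta(z,2t)$ and $C\alpha(z,2t)$ computed for $\nu_\infty$. The limit of $Z$ is a union of boundedly many $2t$-separated subsets of $\bar B$. So the estimates, with their constants multiplied by a fixed factor, cannot fail along the sequence.
\end{proof}

\section{Estimates along Lipschitz graphs}\label{secGraph}

\subsection{Projections}
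Fix a plane $W$ and write $x=(x',x'')\in W\times W^\perp$. Let $\Lambda\ge1$, $\gamma=1/(10\Lambda)$ and $\Co_\gamma=\{|\xi''|\le\gamma|\xi'|\}$. In this section constants may depend on $\Lambda$.

Give the linear maps $S:W^\perp\to W$ the Hilbert--Schmidt norm and put $\pi_Sx=x'-Sx''$. The image $\pi_S\lambda$ of a measure $\lambda$ has Fourier transform $\widehat\lambda(\xi',-S^*\xi')$. Moreover,
\begin{equation}\label{avg}
 \iint H(\xi',-S^*\xi')\,\varrho_\gamma(S)\,d\xi'\,dS=\int_{\R^n}HM_\gamma\,d\xi ,
\end{equation}
where $M_\gamma(\xi',\cdot)$ is the density of $-S^*\xi'$ under $\varrho_\gamma(S)\,dS$. The function $M_\gamma$ is smooth away from $0$ and homogeneous of degree $-m$. It is positive exactly in the interior of $\Co_\gamma$.

For a compactly supported Lipschitz map $a:W\to W^\perp$, set $a^t=\phi_t*a$ and
\[
 \beta^t(x',z')=t^{-1}\bigl(a(x'+tz')-a^t(x')-tDa^t(x')z'\bigr).
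\]
The symbol of $a\mapsto t\beta^t(\cdot,z')$ is bounded by $C(1+|z'|)^2\min(1,|t\xi'|^2)$. Plancherel's theorem therefore gives the following case of Dorronsoro's inequality \cite{Do}:
\begin{equation}\label{dorr}
 \sum_{t\text{ dyadic}}\|\beta^t(\cdot,z')\|_{L^2(W)}^2\le C(1+|z'|)^4\|Da\|_{L^2}^2 .
\end{equation}

\begin{lemma}\label{lemGraph}
Let $a$ be $\Lambda$-Lipschitz and let $|g|\le1$, both vanishing outside $B(0,3)\subset W$. Let $\lambda$ be the image of $g\,dx'$ under $x'\mapsto(x',a(x'))$. Then for $0<\delta<1$,
\[
 \int_{\Co_{2\gamma}}\frac{|\widehat\lambda|^2}{|\xi|^m}\le C,\qquad\int_{\Co_\gamma\cap\{p\le\delta|\xi|^{2\ell}\}}\frac{|\widehat\lambda|^2}{|\xi|^m}\le C\delta^c .
\]
\end{lemma}

\begin{proof}
For $|S|\le3\gamma$, the map $\pi_S$ is bi-Lipschitz on the graph, so $\|\pi_S\lambda\|_{L^2}\le C$. The first estimate follows from \eqref{avg} with $3\gamma$ in place of $\gamma$.

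Choose a smooth $\widehat\psi$ that equals $1$ on $\Co_\gamma\cap\{\frac14\le|\xi|\le\frac12\}$ and is supported in $\Co_{2\gamma}\cap\{\frac18\le|\xi|\le1\}$. We claim that
\begin{equation}\label{weighted}
 \sum_{t\text{ dyadic}}t^m\int_{\R^n}\Bigl(1+\frac{|x''-a(x')|}t\Bigr)^2|\psi_t*\lambda|^2\,dx\le C .
\end{equation}
Without the weight this follows from the first estimate, and the same holds for the kernels $x_i\psi(x)$. We have $|a-a^t|\le Ct$ and $|Da^t|\le C$. For $y$ on the graph,
\[
 x''-a^t(x')=(x''-y'')-Da^t(x')(x'-y')+t\beta^t\bigl(x',\tfrac{y'-x'}t\bigr).
\]
Multiply by $t^{-1}\psi_t(x-y)$ and integrate against $\lambda$. The first two terms give the kernels $x_i\psi(x)$ with bounded coefficients. By Minkowski's inequality, the third has $L^2(\R^n)$ norm at most
\[
 t^{-m/2}\int_W\|\psi(-z',\cdot)\|_{L^2(W^\perp)}\|\beta^t(\cdot,z')\|_{L^2(W)}\,dz' .
\]
Thus \eqref{dorr} proves \eqref{weighted}.

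We may assume that $R=\delta^{-1/2}$ is large. Let $\rho=R^{c_0/2}$ and $\Sigma=\Co_\gamma\cap\{\frac14\le|\xi|\le\frac12,\ p\le R^{-2}\}$. For any $\Lambda$-Lipschitz map $\tilde a$, the set $X=\{|x''-\tilde a(x')|\le\rho\}$ is $r_i$-sparse for every $i$. Let $w$ have spectrum in $\Sigma$, and let $w_j=\Phi_jw$ be as in proposition~\ref{propFUP}. Then
\[
 \|w_j\|^2_{L^2(X)}\le C\rho\,\|w_j\|_{L^2}\|\nabla_{W_j}w_j\|_{L^2}.
\]
To see this, suppose first that $W_j$ contains a unit vector $v$ with $|v''|\ge2\Lambda|v'|$. Lines parallel to $v$ meet $X$ in length at most $C\rho$, and we use $\|h\|_{L^\infty}^2\le2\|h\|_{L^2}\|h'\|_{L^2}$ on each of them. Otherwise $W_j$ is the graph of a linear map of norm at most $2\Lambda$. Every $\xi\in\Co_{2\gamma}$ then has a projection on $W_j$ of length at least $c|\xi|$, so that $\|w_j\|_{L^2}\le C\|\nabla_{W_j}w_j\|_{L^2}$.

Summing over $j$ gives $\|w\|_{L^2(X)}^2\le C\rho^{-1}\|w\|_{L^2}^2$. By duality, every $H\in L^2$ satisfies
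\[
 \int_\Sigma|\widehat H|^2\le C\rho^{-1}\int_X|H|^2+2\int_{\R^n\setminus X}|H|^2\le\frac C\rho\int(1+|x''-\tilde a(x')|)^2|H|^2 .
\]
Apply this to each $\psi_t*\lambda$, after dilation by $1/t$, and sum using \eqref{weighted}.
\end{proof}

\subsection{Absence of concentration}
Let $B$ be normalized. Fix $\chi\in C_c^\infty(2B;[0,1])$ equal to $1$ on $\frac32B$. The \emph{mean projected density} is
\[
 U(x,t)=\iint\varrho_t(\pi_S(x-y))\,\chi(y)\,\varrho_\gamma(S)\,dS\,d\nu(y).
\]

\begin{proposition}\label{propGraph}
There is $C_1$, depending only on $n$, such that for all $\Lambda,M\ge1$ and $\eta>0$ some $\eps>0$ has the following property. Let $B$ be normalized, $\eps$-polarized, and $\eps$-invariant along $W$. Let finitely many $x_i\in B$ and $r_i\in(0,\frac18]$ satisfy $\nu(B(x_i,t))\le Mt^d$ for $t\ge r_i$, and
\[
 |x_i'-x_j'|\ge2(r_i+r_j),\qquad|x_i''-x_j''|\le\tfrac\Lambda2|x_i'-x_j'|\qquad(i\ne j).
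\]
Then
\[
 \sum_ir_i^d\,U(x_i,r_i)\le C_1\sum_ir_i^d+\eta .
\]
\end{proposition}

\begin{proof}
Constants other than $C_1$ may depend on $M$.

\emph{Step 1: a test function.} By Kirszbraun's theorem, the discs $B(x_i',r_i)\times\{x_i''\}$ lie on the graph of a $\Lambda$-Lipschitz map that vanishes outside $B(0,3)$. Let $\lambda$ be the measure with density $\varrho((y'-x_i')/r_i)$ on the $i$-th disc. Its mass is $\sum r_i^d$, and lemma~\ref{lemGraph} applies to it up to a constant factor. Put $G(y)=\int(\pi_S\lambda)(\pi_Sy)\varrho_\gamma(S)\,dS$. Then
\[
 \sum_ir_i^d\,U(x_i,r_i)=\int\chi G\,d\nu,\qquad\widehat G=M_\gamma\widehat\lambda .
\]
Let $P_t$ be the Fourier multiplier $\zeta(t\xi')$ and let $\Delta_t=P_{t/2}-P_t$. Let $e$ be the vector given by the polarization. For small $\delta$ and $s$, put $\kappa(\xi)=\zeta\bigl(p(\xi)/(\delta|\xi|^{2\ell})\bigr)$ and write $G=P_sG+G_1+e\cdot G_2$, where
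\[
 \widehat G_1=(1-\zeta(s\xi'))\,\kappa\,\widehat G,\qquad\widehat G_2=(1-\zeta(s\xi'))(1-\kappa)\frac{L(\xi)^*L(\xi)e}{|L(\xi)e|^2}\,\widehat G .
\]
These functions are smooth, because $\widehat\lambda$ decays rapidly on $\Co_\gamma$. We will choose $\delta$, then $s$, then $\eps$.

\emph{Step 2: coarse and fine scales.} For $y\in2B$, let $h(y)=\min_i(r_i+|y-x_i|)$, and let $t(y)$ be the dyadic number in $(h(y)/200,h(y)/100]$. For $j=1,2$, we claim that
\begin{gather}
 \int_{2B}|P_{t(y)}G_j(y)|^2\,d\nu(y)\le C\int|\widehat G_j|^2|\xi|^m\,d\xi,\label{coarse}\\
 |\Delta_tG_j(y)|\le C\delta^{-N}t/h(y)\qquad(t\le t(y)),\label{fine}
\end{gather}
where $N$ depends only on $n$.

By \eqref{avg}, $G_j=\int g_S\circ\pi_S\;\varrho_{2\gamma}(S)\,dS$ with $\widehat g_S(\xi')=(\widehat G_j/M_{2\gamma})(\xi',-S^*\xi')$, and
\[
 \int\|g_S\|_{L^2}^2\,\varrho_{2\gamma}(S)\,dS\le C\int|\widehat G_j|^2|\xi|^m .
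\]
The operator $P_t$ replaces $g_S$ by $\phi_t*g_S$. Since $\pi_S$ is bi-Lipschitz on the graph, a nonempty set $\{y\in2B:|\pi_Sy-z|\le r,\ t(y)\le r\}$ lies in some $B(x_i,Cr)$ with $r_i\le Cr$. Its measure is thus at most $Cr^d$. So the image of $\nu|_{2B}$ under $y\mapsto(\pi_Sy,t(y))$ is a Carleson measure, and Carleson's embedding theorem \cite[II.2]{St} gives \eqref{coarse}.

Next, $\Delta_tG_j=t^m\Psi_t*\lambda$, where $\widehat\Psi$ is smooth and supported in $\Co_\gamma\cap\{\frac12\le|\xi'|\le2\}$. Hence $\Psi=\operatorname{div}_{x'}\tilde\Psi$ with $|\Psi|+|\tilde\Psi|\le C\delta^{-N}(1+|x|)^{-d-1}$. The discs with $r_i<h(y)/4$ are at distance at least $h(y)/2$ from $y$, and for them \eqref{fine} follows from the decay of $\Psi$. On the other discs the density has gradient at most $C/h(y)$, and we integrate by parts.

\emph{Step 3: the term $G_1$.} For dyadic $t$ and $l\ge0$, let $Z_{t,l}$ be a maximal $2^{-l}t$-separated subset of $\{y\in2B:t(y)=t\}$. Since $h$ is $1$-Lipschitz, the balls $B(z,6t)$, for all $t$ and $z\in Z_{t,0}$, have bounded overlap. They lie in $3B$ and satisfy $\theta(z,t)\le C$. Hence the balls $B(z,t)$ have total energy at most $C$, and those that are not $\eps'$-polarized have total energy at most $C\eps/\eps'$. Use the trivial factor $C2^{dl}$ on these and lemma~\ref{lemCompact} on the others. If $\eps$ is small in terms of $b$ and $l$, we get
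\begin{equation}\label{whitney}
 \sum_t\sum_{z\in Z_{t,l}}\En(z,2^{-l}t)\le C_b2^{bl}.
\end{equation}
If $H$ has spectrum in $B(0,C/\sigma)$ and $Z$ is $\sigma$-separated, then $\sum_Z\sup_{B(z,\sigma)}|H|^2\le C\sigma^{-n}\|H\|_{L^2}^2$. Together with the Cauchy--Schwarz inequality, \eqref{whitney} and lemma~\ref{lemGraph}, this gives
\[
 \int_{2B}|\Delta_{2^{-l}t(y)}G_1(y)|\,d\nu\le C_b2^{bl/2}\Bigl(\sum_{\sigma\text{ dyadic}}\sigma^{-m}\|\Delta_\sigma G_1\|_{L^2}^2\Bigr)^{1/2}\le C_b2^{bl/2}\delta^{c/2}.
\]
Use this when $2^l\le\delta^{-N-1}$, with $b=c/(2N+2)$. Use \eqref{fine} for larger $l$, and \eqref{coarse} for $P_{t(y)}G_1$. For $\eps$ small in terms of $\delta$, we obtain
\[
 \int_{2B}|G_1|\,d\nu\le C\delta^{c/4}\log(1/\delta)+C\delta ,
\]
uniformly in $s$. Fix $\delta$ so that this is at most $\eta/2$.

\emph{Step 4: the term $G_2$.} By \eqref{coarse}, \eqref{fine} and lemma~\ref{lemGraph}, $\int_{2B}|G_2|^2\,d\nu\le C_\delta$. Since $|f-e\nu|\le2\nu$, it follows that $\int\chi|G_2|\,d|f-e\nu|\le C_\delta\eps^{1/2}$.

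The formula for $\widehat G_2$ shows that $G_2=L(D)^*\Xi$ for a smooth $\Xi$. We have $D^i\Delta_t\Xi=t^{m+\ell-i}\Psi_t*\lambda$ with kernels $\Psi$ as in step 2, which vanish for $t\ge4s$. So $|D^i\Xi|\le C_\delta s$ for $i<\ell$. As $\int L(D)^*(\chi\Xi)\cdot df=0$, Leibniz' rule gives $|\int\chi G_2\cdot df|\le C_\delta s$. Thus $|\int\chi\,e\cdot G_2\,d\nu|\le\eta/2$ once $s$ and $\eps$ are small. Fix $s$.

\emph{Step 5: the term $P_sG$.} We have
\[
 \int\chi P_sG\,d\nu=\iint\bigl(\phi_s*\pi_S(\chi\nu)\bigr)(\pi_Sx)\,\varrho_\gamma(S)\,dS\,d\lambda(x).
\]
After rotating $W$ to a fixed position, any weak limit $\nu_\infty$ of $\nu$ as $\eps\to0$ satisfies $\nabla_W\nu_\infty=0$ in $3B$. On $\{|x'|<2,\ |x''|<2\}$ it is then the product of $dx'$ with a measure of bounded mass. So the density of $\pi_S(\chi\nu_\infty)$ is bounded by a constant depending only on $n$. For fixed $s$, the integrand above converges uniformly for $x\in2B$ and $|S|\le\gamma$. It is therefore at most $C_1$ when $\eps$ is small.
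\end{proof}

\section{Stopping times and the dimension estimate}\label{secStop}

From now on the balls $B$ have dyadic radii. Set $K_{t,r}=(\zeta(\cdot/r)-\zeta(\cdot/t))K$ and $K_{0,r}=\zeta(\cdot/r)K$. Then
\begin{equation}\label{onescale}
 |K_{t,2t}*f(x)|\le C\theta(x,t).
\end{equation}
A family of balls is \emph{separated} if the concentric balls of half the radius are disjoint.

\begin{definition}
A ball $B$ of radius $r$ is \emph{$(\kappa,M)$-regular} if there is $\tau:B\to\{0,\frac r2,\frac r4,\dots\}$ such that
\begin{enumerate}[(a)]
\item $\theta(x,t)+|K_{t,r}*f(x)|\le M\theta(B)$ for $x\in B$ and dyadic $t\in[\tau(x),r/2]$;
\item $\sum_i\En(x_i,\tau(x_i))\le\kappa\,\En(B)$ for every separated family of balls $B(x_i,\tau(x_i))$.
\end{enumerate}
\end{definition}

\subsection{Iteration}
\begin{lemma}\label{lemIter}
Let $M\ge1$ and let $G\subseteq B(x_0,r)$ be a Borel set. Put $Z_r=\{x_0\}$. For dyadic $s<r$, let $Z_s$ be a maximal $s$-separated set of points $z\in G$ for which $B(z,s)$ is not $(\frac14,M)$-regular. Let
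\[
 T(x)=\sup_{t<r\text{ dyadic}}\bigl(\theta(x,t)+|K_{t,r}*f(x)|\bigr).
\]
If $\|\mu\|_d\le1$, then
\[
 \int_GT\,d\nu\le CM\sum_{s\le r}\sum_{Z_s}\En(z,s),\qquad\int_GT\,d\mu\le CM\sum_{s\le r}\sum_{Z_s}\nu(B(z,6s)).
\]
\end{lemma}

\begin{proof}
Here regular means $(\frac14,M)$-regular. Given a regular ball $B$, consider those balls $B(x,\tau(x))$ that are themselves regular. Select a maximal separated family among them, in order of decreasing radius, and call its members the children of $B$. Every $x\in B$ with $B(x,\tau(x))$ regular lies in a child of radius at least $\tau(x)$.

Fix $z\in Z_s$. Let generation $0$ be a maximal separated family of regular balls of radius $s/2$ centred in $B(z,s)$. Let generation $j+1$ consist of the children of generation $j$. By (b), generation $j$ has total energy at most $C4^{-j}\En(z,s)$. Therefore the function
\[
 H_{z,s}=1_{B(z,s)}\Bigl(\theta(z,s)+\sum_{j\ge0}\ \sup_{B\text{ in generation }j}\theta(B)1_B\Bigr)
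\]
satisfies $\int H_{z,s}\,d\nu+\int H_{z,s}^2\,d\mu\le C\En(z,s)$. By the Cauchy--Schwarz inequality, $\int H_{z,s}\,d\mu\le C\nu(B(z,6s))$.

Let $x\in B(z,s)$ and $t<s$, and assume that $B(x,t')$ is regular whenever $t<t'<s$. We claim that
\[
 \theta(x,t)+|K_{t,s}*f(x)|\le CMH_{z,s}(x).
\]
For $t=s/2$ this follows from \eqref{onescale}. Otherwise $x$ lies in a ball $B_0$ of generation $0$. Suppose that $x\in B_j$, of radius $s_j>t$ and with stopping function $\tau$. If $\tau(x)\le t$, then (a) bounds $\theta(x,t)+|K_{t,s_j}*f(x)|$ by $M\theta(B_j)$, and we stop. If not, $x$ lies in a child $B_{j+1}$ of radius $s_{j+1}\ge\tau(x)$, and (a) bounds $|K_{s_{j+1},s_j}*f(x)|$ by $M\theta(B_j)$. Summing proves the claim.

For $x\in G$, cut the range of scales at the radii $s$ for which $B(x,s)$ is not regular. This gives $T\le CM\sum_s\sum_{Z_s}H_{z,s}$ on $G$.
\end{proof}

\subsection{Invariant balls are regular}
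We need two tools. The first is the weak type estimate on a $d$-dimensional Lipschitz graph $\Gamma$ (see \cite{CDM} and \cite[chapter 2]{To}): for every finite measure $f$ on $\R^n$,
\begin{equation}\label{weak}
 \Ha^d\bigl(\{y\in\Gamma:\sup_{t<1}|K_{t,1}*f(y)|>M\}\bigr)\le C|f|(\R^n)/M,
\end{equation}
where $C$ depends only on $K$ and on the Lipschitz constant. This is the only place where we use that $K$ is odd. The second is a selection lemma.

\begin{lemma}\label{lemSelect}
Consider finitely many distinct weighted points, some pairs of which are linked. The scale of a link is the dyadic $t$ with $t\le|x_i-x_j|<2t$. If each point has links at no more than $N$ scales, then some subset without links carries at least a fraction $c^N$ of the weight.
\end{lemma}

\begin{proof}
For each dyadic $t$, choose independently a uniformly random translate $\Omega_t$ of $4t\Z^n+B(0,t/2)$. Keep a point if it lies in $\Omega_t$ for each scale $t$ of its links. This happens with probability at least $c^N$. No two points of $\Omega_t$ are at a distance in $[t,2t)$.
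\end{proof}

\begin{proposition}\label{propInv}
For every $\kappa>0$ there are $\eps>0$ and $M$ such that every $\eps$-polarized and $\eps$-invariant ball is $(\kappa,M)$-regular.
\end{proposition}

\begin{proof}
Normalize $B$ and let $W$ be its plane of invariance. Take $\Theta$ large in terms of $\kappa$, and $\Lambda=C_2\Theta$ with $C_2$ a large constant. Define $\gamma$ and $U$ as in section~\ref{secGraph}. A large number $M_1$ will be chosen later. For $x\in B$, let $s(x)$ be the largest dyadic $t\le\frac18$ for which at least one of
\[
 \text{(L) }\ \nu(B(x,t))<t^d/\Theta,\qquad\text{(H) }\ U(x,t)>2C_1,\qquad\text{(S) }\ |K_{t,1}*f(x)|>M_1
\]
holds. If there is none, put $s(x)=\tau(x)=0$. By the definition of $U$,
\begin{equation}\label{tube}
 U(x,t)\ge ct^{-d}\nu\bigl(\{y\in\tfrac32B:|\pi_S(y-x)|\le t/2\text{ whenever }|S|\le\gamma\}\bigr),
\end{equation}
where $c$ depends only on $n$. Hence
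\begin{equation}\label{growth}
 \nu(B(x,t))\le Ct^d\qquad(t\ge s(x)).
\end{equation}
With \eqref{onescale}, this gives (a) for $t\ge s(x)$, with $M=M_1+C$.

\emph{Step 1: low density.} Suppose that (L) holds at $s=s(x)$. Let $\tau(x)$ be the largest dyadic $t\le s/8$ with $\nu(B(x,8t))\le16^{d+1}\nu(B(x,t/2))$, or $0$ if there is none. Iterating the reverse inequality gives $\theta(x,t)\le Ct/(s\Theta)$ for $\tau(x)\le t\le s/8$. So (a) extends to these scales by \eqref{onescale}. Moreover $\En(x,\tau(x))\le C\Theta^{-1}\nu(B(x,\tau(x)/2))$. These points therefore contribute at most $C/\Theta\le\kappa/2$ to (b).

Call the other points with $s(x)>0$ \emph{high}. They satisfy
\begin{equation}\label{lower}
 \nu(B(x,t))\ge ct^d/\Theta\qquad(s(x)\le t\le\tfrac18).
\end{equation}
Fix a dyadic $N\ge400/\gamma$ and put $\tau(x)=Ns(x)$ at high points. Consider a finite separated family of balls $B(x_i,Nr_i)$ with $x_i$ high and $r_i=s(x_i)$. Give $x_i$ the weight $r_i^d$. We show that the total weight is as small as we wish if $M_1$ is large and $\eps$ is small. By \eqref{growth} this proves (b). Applied to a single point, it also gives $\tau\le\frac12$.

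\emph{Step 2: a steep graph.} Link $x_i$ and $x_j$ if $|x_i'-x_j'|\le\frac\gamma4|x_i''-x_j''|$. For such a pair put $\rho=\gamma|x_i-x_j|/100\ge2(r_i+r_j)$. Let $y\in B(x_j,\rho)$ and $z=x_i-y$. Under $\varrho_\gamma(S)\,dS$, the vector $Sz''$ has density at least $c\rho^{-d}$ on $B(0,\gamma|z''|/2)$, a ball that contains $B(z',2r_i)$. By \eqref{lower}, the ball $B(x_j,\rho)$ thus contributes at least $c/\Theta$ to $U(x_i,2r_i)\le2C_1$. Balls that come from different scales have bounded overlap. Hence each point has links at no more than $C\Theta$ scales.

By lemma~\ref{lemSelect}, after losing a factor that depends only on $\Theta$, we may assume that there are no links. The points then lie on the graph of a $\frac4\gamma$-Lipschitz map $a$ vanishing outside $B(0,3)$, and $|x_i'-x_j'|\ge40(r_i+r_j)$.

Suppose that (S) holds at $(x_i,r_i)$. By \eqref{growth} and the smoothness of $K$, we have $|K_{r_i,1}*f|\ge M_1-C$ on $B(x_i,r_i)$. By \eqref{weak}, these points have total weight at most $C_\gamma/M_1$. We discard them, so that (H) holds at all remaining points.

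\emph{Step 3: reducing the slope.} Now link $x_i$ and $x_j$ if $|x_i''-x_j''|>\frac\Lambda2|x_i'-x_j'|$. Let $h(y')=\min_l(r_l+|y'-x_l'|)$ on $W$. Call a pair $(y',t)$ \emph{irregular} if $|\beta^t(y',z')|>\frac18$ for some $|z'|\le1$, or if $h>\gamma t/8$ somewhere in $B(y',t)$.

Let $x_i,x_j$ be linked, let $\rho=|x_i'-x_j'|\le4/\Lambda$, and let $t\in[2\rho,4\rho)$ be dyadic. We claim that $(y',t)$ is irregular for every $y'\in B(x_i',r_i)$. If not, then on the segment $[x_i',x_j']$ the map $a$ is within $\rho/2$ of an affine map, and $h\le\gamma\rho/2$. So each point of the segment $[x_i,x_j]$ is within $4\rho$ of some $x_l$ with $r_l\le\rho$. This segment has length at least $\Lambda\rho/2$. We thus find at least $\Lambda/20$ disjoint balls $B(x_l,\rho)$ within $5\rho$ of it. Since $|x_i''-x_j''|\le4\rho/\gamma$, their points $y$ satisfy $|\pi_S(y-x_i)|\le11\rho$ for $|S|\le\gamma$. By \eqref{tube} and \eqref{lower},
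\[
 U(x_i,16t)\ge c\Lambda/\Theta=cC_2>2C_1 .
\]
As $r_i<16t\le\frac18$, this contradicts the definition of $r_i$.

Next,
\[
 \sum_{t\le1\text{ dyadic}}\bigl|\{y'\in B(0,2):h(y')\le t,\ (y',t)\text{ irregular}\}\bigr|\le C_\gamma .
\]
Indeed, for irregular pairs of the first kind, $\int_{|z'|\le2}|\beta^t(y',z')|^2dz'\ge c_\gamma$ because $\beta^t(y',\cdot)$ is Lipschitz, and \eqref{dorr} applies. For the second kind, $B(y',2t)$ contains a ball of radius $\gamma t/16$ on which $\gamma t/16\le h\le3t$. By Fubini's theorem, these $y'$ have measure at most $C_\gamma|B(0,4)\cap\{\gamma t/16\le h\le3t\}|$, which is summable in $t$.

The discs $B(x_i',r_i)$ are disjoint, and $h\le2r_i$ on the $i$-th one. Each $t$ corresponds to at most $C_\gamma$ scales of links. So the points with links at more than $N_1$ scales have total weight at most $C_\gamma/N_1$.

\emph{Step 4: conclusion.} Apply lemma~\ref{lemSelect} to the other points. The selected family satisfies the hypotheses of proposition~\ref{propGraph}. Since (H) holds at its points, its weight is at most $\eta/C_1$. The weight of the original family is therefore at most
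\[
 C_\Theta\bigl(M_1^{-1}+N_1^{-1}+c^{-N_1}\eta\bigr).
\]
Choose $M_1$ and $N_1$ large, then $\eta$ small, and finally $\eps$ as in proposition~\ref{propGraph}.
\end{proof}

\subsection{Polarized balls are regular}
\begin{proposition}\label{propPol}
There are $\eps_0>0$ and $M_0\ge1$ such that every $\eps_0$-polarized ball is $(\frac14,M_0)$-regular.
\end{proposition}

\begin{proof}
First let $B$ be normalized and $0$-polarized. Take $\eps$ and $M$ from proposition~\ref{propInv} with $\kappa=\frac14$, and apply lemma~\ref{lemIter} to $G=B(0,2)$. If $s\le\frac14$ and $z\in Z_s$, then $B(z,s)$ is $0$-polarized, so it cannot be $\eps$-invariant. By \eqref{E1}, $\sum_{Z_s}\En(z,s)\le Cs^c$. Hence $\int_{2B}T\,d\nu\le C$. For $t\le\frac18$ and a $t$-separated set $Z\subset\bar B$, we get
\[
 \sum_Z\En(z,t)\le C\int_{2B}\theta(x,2t)\,d\nu(x)\le C .
\]
This is \eqref{E0} with $b=0$, and the proof of lemma~\ref{lemCompact} applies to it.

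Now let $B$ be normalized and $\eps_0$-polarized, and let $Z\subset B$ be maximal $t$-separated. If $\eps_0$ is small in terms of $t$, then
\[
 \sum_Z\En(z,t)\le C_3,\qquad\sum_Zt^d\alpha(z,t)^2\le C_3t^c,
\]
with $C_3$ independent of $t$. Take $\eps'$ and $M'$ from proposition~\ref{propInv} with $\kappa=1/(8C_3)$. Call $z\in Z$ exceptional if $B(z,t)$ is not both $\eps'$-invariant and $\eps'$-polarized. The exceptional balls have total energy at most $C_3t^c/\eps'^2+Ct^{-d}\eps_0/\eps'$. This is as small as we wish if we choose the dyadic number $t$, and then $\eps_0$, small.

Assign each $x\in B$ to a ball $B(z,t)$ containing it. If $z$ is exceptional, put $\tau(x)=t/2$. Otherwise use the stopping function of $B(z,t)$. In (b), the points assigned to an exceptional $z$ contribute at most $C\En(z,t)$, and all the others together contribute at most $\frac18$. Property (a) holds with a constant depending on $t$ and $M'$.
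\end{proof}

\begin{proof}[Proof of theorem~\ref{thmDim}]
The statement is local, so we may assume that $f$ is finite. By Besicovitch's differentiation theorem, all small balls centred at $\nu$-almost any point of the open set are $\eps_0$-polarized. Let $G$ be the set of $x\in B(x_0,r)$ such that $B(x,s)$ is $\eps_0$-polarized for all dyadic $s<r$. Proposition~\ref{propPol} and lemma~\ref{lemIter}, with $K=0$, give $\int_GT\,d\nu<\infty$. Countably many such sets cover $\nu$-almost all of the open set. Hence $\limsup_{t\to0}t^{-d}\nu(B(x,t))<\infty$ for $\nu$-almost every $x$, which implies $\nu\ll\Ha^d$.
\end{proof}

\section{Proof of the trace estimate}\label{secProof}

Let $A(D)$ be as in theorem~\ref{thmKernel}. As in \cite{VS}, define
\[
 q=\det(A^*A),\qquad N=\operatorname{adj}(A^*A)A^*,\qquad L=q\operatorname{id}-AN .
\]
Then $\ker L(\xi)=A(\xi)[V]$ for $\xi\ne0$, so $L(D)$ is $d$-cocanceling. Let $\mathcal F$ be the space of finite measures $f$ with $L(D)f=0$ on $\R^n$, with the total variation norm $\|f\|$. For a ball $B$, let $\chi_B\in C_c^\infty(4B;[0,1])$ be the rescaling of a fixed cutoff equal to $1$ on $3B$.

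\subsection{Local smoothing}
\begin{lemma}\label{lemSurgery}
Let $f\in\mathcal F$, let $0<\sigma<\frac1{10}$, and let $B$ have radius $r$. There is $g\in\mathcal F$, supported in $4B$ and with zero integral, such that
\begin{gather*}
 \|g-\chi_B(f-\varrho_{\sigma^2r}*f)\|\le C_4\sigma\nu(6B),\\
 |g-\chi_Bf|\le C_\sigma r^{-1}\,|\cdot|^{1-n}*(1_{5B}\nu).
\end{gather*}
\end{lemma}

\begin{proof}
Let $r=1$. The elliptic operator $q(D)$ has a fundamental solution $\Gamma$, smooth away from $0$, whose derivatives of order less than $\deg q$ are $O(|x|^{1-n})$ near $0$ \cite[theorem 7.1.20]{Ho}. Write $q(D)(\zeta\Gamma)=\delta_0-\psi$ with $\psi\in C_c^\infty$. Put $H=N(D)(\zeta\Gamma)$ and
\[
 v=\sigma^k(\delta_0-\varrho_{\sigma^2})*H_\sigma*f,\qquad g=A(D)(\chi_Bv).
\]
Since $A(D)N(D)f=q(D)f$, we have
\[
 A(D)v=f-\varrho_{\sigma^2}*f-(\psi_\sigma-\varrho_{\sigma^2}*\psi_\sigma)*f .
\]
The last kernel has $L^1$ norm at most $C\sigma$. For $i<k$, the kernel of $f\mapsto D^iv$ has $L^1$ norm at most $C\sigma$ and is bounded by $C_\sigma|x|^{1-n}$. All kernels are supported in $B(0,2\sigma)$. Both estimates now follow from Leibniz' rule.
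\end{proof}

Call a ball $B$ of radius $r$ \emph{almost minimal} if
\[
 \int\chi_B\,d\nu\le\int\chi_B|\varrho_{\sigma^2r}*f|\,dx+(C_4+1)\sigma\nu(6B).
\]

\begin{lemma}\label{lemLocal}
There are $\sigma>0$ and $C_5\ge6$ with the following property. Let $f\in\mathcal F$, and let $\mu$ be absolutely continuous with $\|\mu\|_d\le1$. If all balls of dyadic radius at most $r$ are almost minimal, then every ball $B$ of radius $r$ satisfies
\begin{equation}\label{local}
 \int_B|K_{0,r}*f|\,d\mu\le C_5\,\nu(C_5B).
\end{equation}
\end{lemma}

\begin{proof}
Fix finitely many shifted dyadic lattices such that every ball lies in a cube of comparable size from one of them. For a cube $Q$, let $Q'$ run over its descendants of generation $l$, and set
\[
 \delta(Q)=\sum_{Q'}|f(Q')|-|f(Q)|\ge0 .
\]
These sums telescope: $\sum_{Q\subseteq Q_0}\delta(Q)\le l\,\nu(Q_0)$.

Let $B'$ have radius $s\le r$, and choose $Q\supseteq5B'$ of comparable size. Fix $l$, depending only on $\sigma$ and $n$, so that the cubes $Q'$ have diameter at most $\sigma^3s$. Take a unit vector $e$ with $e\cdot f(Q)=|f(Q)|$. The numbers $|f(Q')|-e\cdot f(Q')$ are nonnegative and sum to $\delta(Q)$. Moving the mass of each $Q'$ to its centre $x_{Q'}$, we get
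\begin{align*}
 \int\chi_{B'}|\varrho_{\sigma^2s}*f|&\le\sum_{Q'}\chi_{B'}(x_{Q'})|f(Q')|+C\sigma\nu(6B')\\
 &\le\int\chi_{B'}\,e\cdot df+\delta(Q)+C\sigma\nu(6B').
\end{align*}
By the Cauchy--Schwarz inequality and almost minimality,
\[
 |f-e\nu|(3B')^2\le2\nu(3B')\int\chi_{B'}(d\nu-e\cdot df)\le2\nu(6B')\bigl(\delta(Q)+C\sigma\nu(6B')\bigr).
\]
Choose $\sigma$ with $C\sigma\le\eps_0^2/4$. If $B'$ is not $\eps_0$-polarized, then $\nu(6B')\le4\eps_0^{-2}\delta(Q)$.

Now apply lemma~\ref{lemIter} with $G=B$ and $M=M_0$. By proposition~\ref{propPol}, the balls $B(z,s)$ with $s<r$ and $z\in Z_s$ are not $\eps_0$-polarized. Each cube $Q$ is associated with boundedly many of them, and these cubes lie in a fixed dilate of $B$. The telescoping bound gives $\int_BT\,d\mu\le C_5\nu(C_5B)$. Finally, $|K_{0,r}*f|\le T$ almost everywhere.
\end{proof}

\subsection{Extremizers}
\begin{proof}[Proof of theorem~\ref{thmKernel}]
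Since $K*A(D)u$ is continuous, by truncation and mollification we may assume that $\|\mu\|_d\le1$ and that $\mu$ has a bounded, compactly supported density. Then $y\mapsto K(\cdot-y)$ is continuous from $\R^n$ to $L^1(\mu)$ and vanishes at infinity. So $\mathcal N(f)=\int|K*f|\,d\mu$ is weak-$*$ continuous on the unit ball of $\mathcal F$. It attains its maximum $C_*$ at some $f$ with $\|f\|=1$. We must bound $C_*$ independently of $\mu$.

For small $r$, the estimate \eqref{local} holds for $f$, because $\|K_{0,r}\|_{L^1}\le Cr^m$ and the density of $\mu$ is bounded. Assume that it holds for all dyadic radii less than $r$. Let $B$ have radius at most $r$, and let $g$ be given by lemma~\ref{lemSurgery}. We claim that
\begin{equation}\label{Ng}
 \mathcal N(g)\le C_6\,\nu(6B),
\end{equation}
with $C_6$ independent of $\mu$ and $r$.

Rescale so that $B=B(0,1)$, and fix a dyadic $\rho\le1/(2C_5)$. Covering $5B$ by balls of radius $\rho$ and using \eqref{local}, we get $\int_{5B}|K_{0,\rho}*f|\,d\mu\le C\nu(6B)$. On $5B$, the operator $f\mapsto K*(\chi_Bf)-\chi_B\,K_{0,\rho}*f$ has a kernel bounded by $C|x-y|^{1-d}1_{5B}(y)$. With the pointwise bound of lemma~\ref{lemSurgery}, this gives
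\[
 |K*g|\le|K_{0,\rho}*f|+C\,|\cdot|^{\frac12-d}*(1_{5B}\nu)\qquad\text{on }5B .
\]
Outside $5B$ we have $|K*g(x)|\le C\nu(6B)|x|^{-d-1}$, because $g$ has zero integral. Integrating against $\mu$ proves \eqref{Ng}.

By extremality, $C_*\|f\|=\mathcal N(f)\le C_*\|f-g\|+C_6\nu(6B)$. By lemma~\ref{lemSurgery},
\[
 \|f-g\|\le\|f\|-\int\chi_B\,d\nu+\int\chi_B|\varrho_{\sigma^2}*f|+C_4\sigma\nu(6B).
\]
Suppose that $C_*\ge C_6/\sigma$. Then $B$ is almost minimal, and lemma~\ref{lemLocal} gives \eqref{local} for the radius $r$. By induction \eqref{local} holds for all dyadic radii. Letting $r\to\infty$, Fatou's lemma gives $C_*=\mathcal N(f)\le C_5$. In every case $C_*\le\max(C_5,C_6/\sigma)$.
\end{proof}

\section{Necessary and sufficient conditions}\label{secNec}

\begin{proposition}\label{propOdd}
Let $A(D)$ be elliptic and let $m\le\min(k,n-1)$ be odd. The estimate
\begin{equation}\label{trace}
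 \int_{\R^n}|D^{k-m}u|\,d\mu\le C\|\mu\|_{n-m}\|A(D)u\|_{L^1}
\end{equation}
holds for all $u\in C_c^\infty(\R^n;V)$ and all $\mu$ if and only if $A(D)$ is canceling on every subspace of dimension $m+1$.
\end{proposition}

\begin{proof}
The multiplier $(2\pi i)^{-m}\xi^{\otimes(k-m)}\otimes(A^*A)^{-1}A^*(\xi)$ maps $A(D)u$ to $D^{k-m}u$. It is odd, smooth away from $0$ and homogeneous of degree $-m$. Its kernel is therefore odd, smooth away from $0$ and homogeneous of degree $m-n$. Theorem~\ref{thmKernel}, applied to its entries, gives \eqref{trace}.

Conversely, let $\dim\Pi=m+1$, let $v\in C_c^\infty(\Pi;V)$ and let $\mu_0$ be a measure on $\Pi$. On $\Pi\times\Pi^\perp$, take $u(y,z)=v(y)\zeta(z/R)$ and $\mu=\mu_0\otimes dz$, so that $\|\mu\|_{n-m}\le C\|\mu_0\|_1$. Divide \eqref{trace} by $R^{n-m-1}$ and let $R\to\infty$. This gives
\begin{equation}\label{restricted}
 \int_\Pi|D^{k-m}v|\,d\mu_0\le C\|\mu_0\|_1\|A_\Pi(D)v\|_{L^1(\Pi)},
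\end{equation}
where $A_\Pi$ is the restriction of the symbol to $\Pi$. For $\mu_0=|y|^{-m}dy$ this is a Hardy inequality. By \cite{BVS}, it holds for an elliptic operator only if that operator is canceling on $\Pi$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thmMain}]
The sufficiency is proposition~\ref{propOdd} with $m=1$. The necessity is due to \cite{GRVS}, and can also be seen as follows. The derivation of \eqref{restricted} did not use ellipticity. For $m=1$, take $\mu_0=|g|\,dy$, so that $\|\mu_0\|_1\le\sqrt\pi\|g\|_{L^2}$. By duality, $\|D^{k-1}v\|_{L^2}\le C\|A_\Pi(D)v\|_{L^1}$. By theorem~\ref{thmVS}, $A_\Pi$ is elliptic and canceling for every two-dimensional $\Pi$.
\end{proof}

Proposition~\ref{propOdd} fails for even $m$. The operator $A(D)u=(\Delta u,\partial_3^2u)$ is elliptic and canceling on $\R^3$. If \eqref{trace} held with $m=2$ and $\mu$ the length measure on the $x_3$-axis, the same limit would give the false estimate $|v(0)|\le C\|\Delta v\|_{L^1(\R^2)}$. We do not know the exact condition in this case.

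\begin{openproblem}
For even $m$, which elliptic operators satisfy \eqref{trace}?
\end{openproblem}

\section{Functions of bounded deformation}\label{secBD}

The symmetric derivative $\nabla_su=\frac12(Du+Du^*)$ is elliptic. If a symmetric form lies in the range of its symbol at $\xi$, the associated quadratic form vanishes on $\xi^\perp$. As $\xi\neq0$ runs over a two-dimensional subspace, these hyperplanes cover $\R^n$. So theorem~\ref{thmMain} applies:
\begin{equation}\label{korn}
 \int_{\R^n}|u|\,d\mu\le C\|\mu\|_{n-1}\|\nabla_su\|_{L^1}.
\end{equation}
Recall that $u\in BD(\Omega)$ if $u\in L^1(\Omega;\R^n)$ and $\nabla_su$ is a finite measure. Let $S_u$ be the set of points that are not Lebesgue points of $u$, and let $J_u$ be its jump set. By \cite[theorem 6.1]{ACDM}, $|\nabla_su|(S_u\setminus J_u)=0$.

\begin{corollary}
If $\Omega\subseteq\R^n$ is open and $u\in BD(\Omega)$, then $\Ha^{n-1}(S_u\setminus J_u)=0$.
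\end{corollary}

\begin{proof}
Otherwise Frostman's lemma gives a measure $\mu\ne0$ with $\|\mu\|_{n-1}\le1$, supported in a compact set $F\subseteq S_u\setminus J_u$.

We first pass to the Hardy--Littlewood maximal function $\mathcal M$, as in \cite{Ad}. Given a Borel function $r(x)>0$, spread the mass of $\mu$ at $x$ uniformly over $B(x,r(x))$. The resulting measure is absolutely continuous, and the mass it gives to $B(z,\rho)$ is at most
\[
 C\int\min(1,\rho/|x-z|)^n\,d\mu(x)\le C\rho^{n-1}.
\]
By \eqref{korn} and mollification, $\int\mathcal Mv\,d\mu\le C|\nabla_sv|(\R^n)$ for compactly supported $v\in BD(\R^n)$.

Cover $F$ by balls $B_i$ of small radius $\rho$, centred on $F$, such that the balls $4B_i$ have bounded overlap. By the Poincar\'e inequality in $BD$ (see \cite{ACDM}), there are affine maps $R_i$ with $\nabla_sR_i=0$ such that $v_i=\chi_{B_i}(u-R_i)$ satisfies $|\nabla_sv_i|(\R^n)\le C|\nabla_su|(4B_i)$. On $B_i$,
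\[
 o(x):=\min_{a\in\R^n}\limsup_{t\to0}\frac1{|B(x,t)|}\int_{B(x,t)}|u-a|\le\mathcal Mv_i(x).
\]
Hence $\int o\,d\mu\le C|\nabla_su|(F+B(0,4\rho))$, which tends to $C|\nabla_su|(F)=0$ as $\rho\to0$. This is impossible, since $o>0$ on $S_u$.
\end{proof}

\end{document}
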